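\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\fp}{\operatorname{fp}\!\int}
\newcommand{\ngl}{O(\delta^\infty)}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic stability to all orders of the $\phi^4$ kink\\ under general perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We perturb a static or moving kink of the $\phi^4$ model by arbitrary data of size $\delta$ in the energy space, with no symmetry or decay assumption. We prove that the kink has an asymptotic velocity and that, as $t\to\infty$, the solution differs locally from a travelling kink by $O(\delta^N)$ for every $N$. Thus both the internal mode and the threshold resonance are damped to all orders. We do not prove that the remainder tends to zero.
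\end{abstract}

\section{Introduction}

We study the long time behaviour of solutions near a kink of the $\phi^4$ model
\begin{equation}\label{eq:phi4}
\Box\phi+W'(\phi)=0,\qquad W(\phi)=\tfrac12(1-\phi^2)^2,\qquad \Box=\partial_t^2-\partial_x^2,\qquad (t,x)\in\R^{1+1}.
\end{equation}
The static kink is $H(x)=\tanh x$. For $|c|<1$ and $\gamma=(1-c^2)^{-1/2}$, the travelling kink $H(\gamma(x-ct))$ has Cauchy data $\mathbf H_c=(H(\gamma x),-c\gamma H'(\gamma x))$. Write $\boldsymbol\phi=(\phi,\phi_t)$, $\cH(J)=H^1(J)\times L^2(J)$ and $\cH=\cH(\R)$. Equation \eqref{eq:phi4} is globally well posed in $\mathbf H_0+\cH$, and the kinks are orbitally stable \cite{HPW,KMMV}. We prove the following.

\begin{theorem}\label{thm:main}
For every $c_0\in(-1,1)$ there is $\delta_0>0$ with the following property. Let $\phi$ solve \eqref{eq:phi4} with
$\|\boldsymbol\phi(0)-\mathbf H_{c_0}\|_{\cH}\le\delta\le\delta_0$.
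Then there are $c_+=c_0+O(\delta)$ and $X\in C^1(\R)$ such that $X(t)/t\to c_+$ as $t\to+\infty$ and, for every $N$ and every bounded interval $J$,
\begin{equation}\label{eq:main}
\limsup_{t\to+\infty}\Big(\|\boldsymbol\phi(t,X(t)+\cdot)-\mathbf H_{c_+}\|_{\cH(J)}+|\dot X(t)-c_+|\Big)\le C\delta^N .
\end{equation}
The constant $C$ depends only on $c_0$, $N$ and $J$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item Asymptotic stability in the usual sense would say that the left side of \eqref{eq:main} vanishes. This remains open. Near each vacuum, \eqref{eq:phi4} has small formal breathers to all orders, and the obstruction to their existence is exponentially small \cite{SK,GGSZ}. Our estimates do not see effects of that size, and do not exclude such an object staying at a large distance from the kink.
\item The theorem depends on the nonlinearity. The sine--Gordon kink also has a threshold resonance. Its wobbling kinks \cite{Se,AMP} at distance $\delta$ from the kink oscillate forever with local amplitude of order $\delta^2$, so \eqref{eq:main} is false there for $N>2$.
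\item Kowalczyk, Martel and Mu\~noz \cite{KMM} proved asymptotic stability of $H$ for odd perturbations. Oddness removes both the motion of the kink and the resonance, which is even. The odd theory was extended to other potentials by Kowalczyk and Martel \cite{KM} and, for many internal modes, by Cuccagna and Maeda \cite{CM}. Delort and Masmoudi \cite{DM} obtained dispersive estimates for odd localized data on a long finite time interval.
\item Without symmetry, Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{KMMV} treated kinks with neither internal mode nor resonance. Moving kinks with internal modes were left open in \cite{CM}. Chen, Li and Yang \cite{CLY} recently settled the case of one internal mode under a repulsivity condition, and report independent work of Kowalczyk and Martel on several modes. The condition in \cite{CLY} excludes a resonance, so it covers some perturbations of $W$ but not $W$ itself.
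\item When a resonance is present and is not removed by parity, there are results for localized perturbations of the sine--Gordon kink, see \cite{CL}, and for the cubic Klein--Gordon soliton on long finite intervals \cite{PP}. For general perturbations of the $\phi^4$ kink we know of no earlier result, valid for all times, beyond orbital stability.
\end{itemize}
\end{remark}

As in \cite{CM}, the proof consists of two virial estimates and a Fermi Golden Rule (FGR), but the estimates are of a different kind. The Darboux transform of the linearized operator has a constant potential, so there is no repulsivity, and the nonlinearity focuses slow waves. We therefore make no attempt to prove that slow waves disperse.

The first virial estimate concerns the momentum on one side of a moving wall. The wall is chosen by a maximization which keeps it away from concentrations of energy. As a result, at late times and away from such concentrations, a region of size $T$ contains on average radiation of energy $O(\delta^{1/2}T^{-1/2})$. This is just small enough for the radiation to interact weakly with itself during a time $T$. The second virial estimate controls its interaction with the slow waves. An induction on $T$ then shows that waves of nonzero group velocity are eventually $O(\delta^N)$. Finally, the FGR shows that the internal mode and the resonance cannot be larger than this allows, since both emit such waves at their second harmonic.

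Several ideas come from elsewhere. Convex functionals which ignore the interior of clusters were introduced in $N$-body scattering by Graf \cite{Gr} and Derezi\'nski \cite{De}. Our second estimate is a bilinear virial estimate in the spirit of \cite{PV,IT}, and it is combined with Shatah's normal form \cite{Sh}. For the nonlinear FGR see \cite{SW,KMM}; we test against a truncated generalized eigenfunction as in \cite{KM}. Lindblad, L\"uhrmann, Schlag and Soffer \cite{LLSS} showed, for a model equation, that a threshold resonance radiates at its second harmonic. Coupling integrals like those of Section \ref{sec:coef} were computed in the physics literature \cite{FLR,LEZ}.

\subsection{Internal mode, resonance and Darboux transform}

The linearized operator is $L_1=-\partial_x^2+6H^2-2$. Set $L_D=-\partial_x^2+4$ and $\mathcal D=(\partial_x-2H)(\partial_x-H)$. From $H'=1-H^2$ one gets the classical identities
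\begin{equation}\label{eq:darboux}
L_1\mathcal D=\mathcal DL_D,\qquad \mathcal D^*\mathcal D=L_D(L_D-3),\qquad \mathcal D\mathcal D^*=L_1(L_1-3).
\end{equation}
The eigenvalues of $L_1$ are $0$ and $3$, with eigenfunctions $H'$ and $Y=H\sech x$. The continuous spectrum is $[4,\infty)$. The functions
\[
\psi_z=\mathcal De^{zx}=(3H^2-3zH+z^2-1)e^{zx}
\]
solve $L_1\psi_z=(4-z^2)\psi_z$. Let $k(\tau)=\sqrt{\tau^2-4}$. For $\tau$ near $2$ and $z^2=4-\tau^2$ put
\[
\varphi_0(\tau)=\tfrac12(\psi_z+\psi_{-z}),\qquad \varphi_1(\tau)=\tfrac1{2z}(\psi_z-\psi_{-z}).
\]
These solutions of $L_1\varphi=\tau^2\varphi$ are analytic in $\tau$ and have Wronskian $(1-z^2)(4-z^2)$. The threshold resonance is $\varphi_0(2)=3H^2-1$.

\subsection{The Fermi Golden Rule coefficients}\label{sec:coef}

Fix an even $\chi\in C^\infty(\R)$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Define a finite part integral, extended linearly, by
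\[
\fp H^ne^{zx}dx=\mathfrak f(z)J_n(z),\qquad \mathfrak f(z)=\frac{-\pi}{\sin(\pi z/2)},
\]
where $J_0=0$, $J_1=1$ and $J_{n+1}=J_{n-1}+\frac znJ_n$.

\begin{lemma}\label{lem:fp}
If $r$ is large, $|\Re z|\lesssim1/r$ and $1\le|\Im z|\le5$, then for every $M$
\[
\int\chi(x/r)H^ne^{zx}dx=\fp H^ne^{zx}dx+O(r^{-M}).
\]
\end{lemma}
\begin{proof}
Call the left side $I_n$. By nonstationary phase, $I_0$ and $\int\chi'(x/r)H^ne^{zx}dx$ are $O(r^{-M})$. Since $(H^n)'=n(H^{n-1}-H^{n+1})$, integration by parts gives $n(I_{n-1}-I_{n+1})+zI_n=O(r^{-M})$. Finally $I_0-I_2$ is exponentially close to $\int\sech^2x\,e^{zx}dx=-z\mathfrak f(z)$.
\end{proof}

For $j,l\in\{0,1\}$ set
\[
\Gamma_Y(\tau)=\int HY^2\psi_{ik(\tau)}dx,\qquad
\Gamma^\pm_{jl}(\tau_1,\tau_2)=\fp H\varphi_j(\tau_1)\varphi_l(\tau_2)\psi_{\pm ik(\tau_1+\tau_2)}dx .
\]
These functions are analytic near $2\sqrt3$ and near $(2,2)$ respectively.

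\begin{lemma}\label{lem:coef}
We have $\Gamma_Y(2\sqrt3)\ne0$ and
\begin{equation}\label{eq:coerc}
\sum_\pm\Big|\sum_{j,l}\Gamma^\pm_{jl}(2,2)\alpha_j\alpha_l\Big|\gtrsim|\alpha_0|^2+|\alpha_1|^2\quad\text{for all }(\alpha_0,\alpha_1)\in\C^2 .
\end{equation}
\end{lemma}
\begin{proof}
The recursion gives $J_2=z$, $J_3=1+\frac12z^2$, $J_4=\frac43z+\frac16z^3$, and
\begin{gather*}
J_5=1+\tfrac56z^2+\tfrac1{24}z^4,\qquad J_6=\tfrac{23}{15}z+\tfrac13z^3+\tfrac1{120}z^5,\\
J_7=1+\tfrac{49}{45}z^2+\tfrac7{72}z^4+\tfrac1{720}z^6 .
\end{gather*}
With $z=i\sqrt8$ we find
\[
\Gamma_Y(2\sqrt3)=\mathfrak f(z)(-3J_7+3zJ_6+12J_5-3zJ_4-9J_3)=12\,\mathfrak f(z)\neq0 .
\]

Next let $\zeta=\pm i\sqrt{12}$ and $s=z_1+z_2$, and compute modulo $z_1^2$ and $z_2^2$. Then $s^2=2z_1z_2$, $s^3=0$ and
\[
\psi_{z_1}\psi_{z_2}=\big((3H^2-1)^2-3sH(3H^2-1)+\tfrac92s^2H^2\big)e^{sx}.
\]
Write $\fp H^{1+m}(3H^2-1)^{2-m}(3H^2-3\zeta H-13)e^{zx}dx=\mathfrak f(z)q_m(z)$. Then
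\begin{align*}
q_0&=-40-\tfrac{213}5z^2-3z^4+\tfrac3{80}z^6-\zeta\big(\tfrac{102}5z+6z^3+\tfrac9{40}z^5\big),\\
q_1&=-\tfrac{146}5z-4z^3+\tfrac3{40}z^5-\zeta\big(6+6z^2+\tfrac38z^4\big),\\
q_2&=-10-4z^2+\tfrac18z^4-\zeta\big(4z+\tfrac12z^3\big).
\end{align*}
At $z=\zeta$ we have $q_0=-256$, $q_0'=3q_1=\frac{624}5\zeta$, $q_0''=\frac{1464}5$, $q_1'=\frac{484}5$ and $q_2=32$. Hence $(q_0-3sq_1+\frac92s^2q_2)(\zeta+s)=-256$, that is,
\[
\fp H\psi_{z_1}\psi_{z_2}\psi_\zeta\,dx=-256\,\mathfrak f(\zeta+z_1+z_2).
\]
So $\Gamma^\pm_{jl}(2,2)=-256\,\mathfrak f^{(j+l)}(\pm i\sqrt{12})$. The functions $\mathfrak f,\mathfrak f''$ are odd, $\mathfrak f'$ is even, and none of them vanishes on $i\R\setminus\{0\}$. If the left side of \eqref{eq:coerc} is zero, then $\alpha_0\alpha_1=0$ and $\mathfrak f(\zeta)\alpha_0^2+\mathfrak f''(\zeta)\alpha_1^2=0$, so $\alpha_0=\alpha_1=0$. Homogeneity gives \eqref{eq:coerc}.
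\end{proof}

\section{Modulation and transformed equation}

The densities
\[
e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad p=-\phi_t\phi_x,\qquad \sigma=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi)
\]
satisfy $e_t+p_x=0$, $p_t+\sigma_x=0$ and $|p|\le e$. Let $E=\int e\,dx$. The static kink has energy $4/3$.

A Lorentz boost of a finite energy solution is a finite energy solution with the same limits at $x=\pm\infty$. In the rest frame of $\mathbf H_{c_0}$ its energy is $(1-c_0^2)^{-1/2}\int(e-c_0p)dx$. Since $\mathbf H_{c_0}$ is a critical point of this functional, we may work in that frame and assume
\[
E\le\tfrac43+C\delta^2,\qquad \phi(t,\pm\infty)=\pm1 .
\]
We return to the original frame at the end of Section \ref{sec:main}.

\begin{lemma}[Modulation]\label{lem:mod}
There is $y\in C^1(\R)$ such that $\mathbf u=(u,u_2):=(\phi-H(\cdot-y),\phi_t)$ satisfies $\|\mathbf u(t)\|_{\cH}+|\dot y(t)|\lesssim\delta$ for all $t$.

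Moreover there are continuous functions $c(t_0)$ and $x_*(t_0)$, with $|c|+|x_*-y(t_0)|\lesssim\delta$, such that for each $t_0$ the function
\begin{equation}\label{eq:w}
w(t,x)=\phi\big(t_0+\gamma(t+cx),\,x_*+\gamma(x+ct)\big)-H(x),\qquad\gamma=(1-c^2)^{-1/2},
\end{equation}
satisfies $|w|\lesssim\delta(1+|t|+|x|)$ and
\begin{equation}\label{eq:orth}
\iint\chi(t)\,t^j\,w(t,x)H'(x)\,dxdt=0,\qquad j=0,1 .
\end{equation}
\end{lemma}
\begin{proof}
With $g=\phi_x-(1-\phi^2)$ we have $\|\phi_t\|_{L^2}^2+\|g\|_{L^2}^2=2(E-\frac43)$. Translate so that $\phi(t,0)=0$. Then $v=\phi-H$ satisfies $v=\sech^2x\int_0^x(g-v^2)\cosh^2x'\,dx'$, and a continuity argument in $x$ gives $\|v\|_{H^1}\lesssim\delta$. As usual, we fix $y$ by $\int uH'(\cdot-y)dx=0$. Differentiating this condition gives $|\dot y|\lesssim\delta$.

In \eqref{eq:orth}, change variables so that $(c,x_*)$ appears only in the test functions. We have $|\phi(t,x)-H(x-y(t_0))|\lesssim\delta\langle t-t_0\rangle$. So the two integrals, as functions of $(c,x_*)$, are $O(\delta)$-close in $C^2$ to those for $\phi=H(\cdot-y(t_0))$. For the latter, $w=(x_*-y(t_0)+ct)H'$ to first order. The implicit function theorem applies.
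\end{proof}

Let $\omega=\omega(D)=\sqrt{4-\partial_x^2}$ and $U=u_2-i\omega u$, so that $u=\frac i2\omega^{-1}(U-\overline U)$. Then
\begin{equation}\label{eq:U}
(\partial_t+i\omega)U=\mathcal N(u)+\mathfrak r,\qquad \mathcal N(u)=-6u^2-2u^3 .
\end{equation}
Here $\mathfrak r=6(1-H^2)u+6(1-H)u^2-i\dot y\,\omega H'$, with $H$ evaluated at $x-y(t)$. This term is $O(\delta)$ in $L^2$ and decays exponentially as $x-y\to+\infty$.

\section{Main estimates and proof of Theorem \ref{thm:main}}\label{sec:main}

Throughout the paper
\[
R=\delta^{-1/100},\qquad \eps=\delta^{1/5},\qquad P_\kappa=1-\chi(D/\kappa),\qquad P_\kappa^\pm=1_{\pm D>0}P_\kappa\qquad(0<\kappa\le1).
\]
Implicit constants may depend on fixed parameters such as $N,n,\kappa,A$, and $\delta$ is taken small in terms of these. They never depend on $\delta$, on the solution, on the scales $T,\lambda$, or on the base point $(t_0,x_0)$.

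An estimate holds \emph{at late times} if for every $D_0$ there is $t_*$ such that it holds whenever $t_0\ge t_*$ and $|x_0-y(t_0)|\le D_0$. The time $t_*$ may depend on everything, but the constant in the estimate does not depend on $D_0$. A quantity is $\ngl$, or \emph{negligible}, if for each $N$ it is $O(\delta^N)$ at late times.

\begin{proposition}[Asymptotic velocity]\label{prop:vel}
The limit $c_+=\lim_{t\to\infty}y(t)/t=O(\delta)$ exists. For each $T\ge\delta^{-4}$, at late times, $|y(t_0+T)-y(t_0)-c_+T|\lesssim T^{3/4}$.
\end{proposition}

For a small absolute constant $c_*>0$, define the region of low energy density
\[
\mathcal G_\lambda=\Big\{(t,x):\ \int_{|x'-x|\le r}e(t,x')dx'\le\frac{c_*r}\lambda\ \text{ for all }r\in[\lambda^{1/2},7\delta\lambda]\Big\}.
\]

\begin{proposition}[First virial estimate]\label{prop:vir}
For $A\ge1$ and $\lambda\ge\delta^{-3}$, at late times,
\[
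\iint_{\mathcal G_\lambda\cap\{|t-t_0|\le A\lambda,\ |x-x_0|\le A\lambda\}}(\phi_x+c_+\phi_t)^2dxdt\lesssim\delta^{1/2}\lambda^{1/2}.
\]
\end{proposition}

This estimate is the main input for the next one.

\begin{proposition}[Absence of fast waves]\label{prop:rad}
For every $\kappa\in(0,1]$,
\[
\|P_\kappa\mathbf u(t_0)\|_{\cH(\{R\le|x-y(t_0)|\le1/\delta\})}=\ngl .
\]
\end{proposition}

\begin{proposition}[FGR estimate]\label{prop:FGR}
The function $w$ in \eqref{eq:w} satisfies $\|w\|_{L^2(|t|,|x|\le10R)}=\ngl$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:vel}--\ref{prop:FGR}]
Let $\mathcal K_{t_0}(t,x)=H(\gamma(x-x_*-c(t-t_0)))$ and $d=\phi-\mathcal K_{t_0}$. The energy bound makes $d$ uniformly H\"older continuous in $(t,x)$. So Proposition \ref{prop:FGR} gives
\begin{equation}\label{eq:dsmall}
|d|=\ngl\quad\text{for }|t-t_0|\le9R,\ |x-x_*|\le9R .
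\end{equation}
Consider the subregion $2R\le x-x_*\le8R$. There $(1-P_1)\phi-1$ and its $x$-derivative are negligible. Its second time derivative is bounded, by \eqref{eq:phi4}, so its first time derivative is negligible too. Together with Proposition \ref{prop:rad}, this shows that $d_t$ and $d_x$ are negligible in $L^2$ on each time slice of the subregion.

Now $(\partial_t\mp\partial_x)(d_t\pm d_x)=O(|d|)$. Integrating along characteristics from the times $t_0\mp5R$, we get
\begin{equation}\label{eq:denergy}
\|(d,d_t)(t_0)\|_{\cH(|x-x_*|\le R)}=\ngl .
\end{equation}

By \eqref{eq:dsmall}, the kinks $\mathcal K_{t_0}$ and $\mathcal K_{t_0+s}$ agree up to $\ngl$ near $(t_0,x_*)$ when $|s|\le2$. Comparing their zeros gives
\[
c(t_0+s)=c(t_0)+\ngl,\qquad x_*(t_0+s)=x_*(t_0)+sc(t_0)+\ngl .
\]
We iterate this up to $s=T=\delta^{-4N}$ and compare with Proposition \ref{prop:vel}. This gives $|c(t_0)-c_+|\lesssim T^{-1/4}=\delta^N$ at late times.

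Set $X=\chi*x_*/\int\chi$. Then $X-y$ and $\dot X$ are $O(\delta)$, while $X-x_*$ and $\dot X-c_+$ are negligible. Hence \eqref{eq:denergy} gives \eqref{eq:main} in the present frame. The energy estimate for the difference of two solutions carries \eqref{eq:denergy} to spacelike segments of fixed length centred on the timelike curve $x=X(t)$. So \eqref{eq:main} holds in the original frame for the image of this curve.

We have assumed that $\delta$ is small in terms of $N$ and $J$. For the remaining $\delta\le\delta_0$, \eqref{eq:main} follows from Lemma \ref{lem:mod} by enlarging $C$.
\end{proof}

\section{First virial estimate}

By the conservation laws there is a Lipschitz function $\Psi$ with
\[
\Psi_x=\int_{-\infty}^xe-\frac E2,\qquad \Psi_t=-\int_{-\infty}^xp,\qquad(\Psi_{xx},\Psi_{xt},\Psi_{tt})=(e,-p,\sigma).
\]
Thus $|\Psi_x|\le E/2$. For a vector $(V_0,V_1)$,
\begin{equation}\label{eq:hess}
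(V_0\partial_t+V_1\partial_x)^2\Psi=(V_0\phi_x+V_1\phi_t)^2+(V_0^2-V_1^2)\mathcal L,
\end{equation}
where $\mathcal L=\frac12(\phi_t^2-\phi_x^2)-W(\phi)$. We first show that the last term averages out where the energy is small.

\begin{lemma}\label{lem:stress}
Let $\ell$ be large, $|v|\le\frac12$ and $\int_{|x-x_1|\le4\ell}e(t_1,x)dx\lesssim1/\ell$. Let $\zeta$ be supported in $\{|t-t_1|,|x-x_1|\le\ell\}$, with $|\nabla^j\zeta|\lesssim\ell^{-j}$ for $j\le2$. Then for every $\eta>0$
\[
\Big|\iint\zeta^2\mathcal L\Big|\le\eta\iint\zeta^2(\phi_x+v\phi_t)^2+C_\eta\ell^{-2}.
\]
\end{lemma}
\begin{proof}
Let $Q=\{|t-t_1|,|x-x_1|\le2\ell\}$ and $\partial_v=\partial_x+v\partial_t$. Since $(\partial_x\pm\partial_t)\Psi_x\ge0$, the oscillation of $\Psi_x$ on $Q$ is $O(1/\ell)$. Also $\partial_v\Psi_x\ge e/2$. So $\int e\lesssim1/\ell$ along segments in $Q$ that are horizontal or parallel to $\partial_v$.

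In particular $\phi$ is close to one vacuum on $Q$, say to $1$. In this proof put $u=\phi-1$ and $f=\zeta u$, and let $\|\cdot\|$ be the $L^2_{t,x}$ norm. Then $\|u\|_{H^1(Q)}\lesssim1$, $(\Box+4)u=O(u^2)$ and $\mathcal L=\frac14\Box(u^2)+u^3+\frac12u^4$. Hence
\begin{equation}\label{eq:L}
\iint\zeta^2\mathcal L=O(\ell^{-2})+\iint f^2u+\tfrac12\|fu\|^2 .
\end{equation}

Let $Z=\|\zeta\partial_vu\|+\ell^{-1}$, so that $\|\partial_vf\|\lesssim Z$. Let $\sharp$ denote translation in $(t,x)$ by the half period $\frac\pi2(1-v^2)^{-1/2}(1,v)$. On each line parallel to $\partial_v$ we use $\sup f^2\lesssim\int|f\partial_vf|$ and $\int u^2\lesssim1/\ell$. This gives
\[
\|fu\|^2+\|fu^\sharp\|^2\lesssim\ell^{-1}\|f\|\|\partial_vf\|\lesssim\ell^{-1}Z .
\]
Consequently $\|(\Box+4)f\|\lesssim\ell^{-1}+\|fu\|\lesssim Z$. In the frequency variables of the frame with velocity $v$, we have $|1+e^{i\pi\tau/2}|\lesssim|\xi|+|\tau^2-\xi^2-4|$. Therefore $\|f+f^\sharp\|\lesssim Z$, and also $\|\zeta(u+u^\sharp)\|\lesssim Z$. By translation invariance,
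\[
2\iint f^2u=\iint fu\,\zeta(u+u^\sharp)+\iint u^\sharp(f^\sharp-f)(f^\sharp+f)=O(\ell^{-1/2}Z^{3/2}).
\]
Insert these bounds in \eqref{eq:L} and use Young's inequality.
\end{proof}

We now construct the wall. Fix $K=\zeta_0^2$ with $\zeta_0\in C_c^\infty((-1,1)^2)$ and $\iint K=1$. Let $h$ be the even convex function with $h(0)=0$ and
\[
h'(a)=a+(E/2-3\delta)\min(a/\delta,1)\qquad(a\ge0).
\]
Then $1\le h''\le1/\delta$, $h''=1$ for $|a|>\delta$, and $h'(3\delta)=E/2$.

Fix a smooth even function $\mathfrak l\ge1$, equal to $1$ on $[-1,1]$ and to $|s|^{2/3}$ for large $|s|$. Given $t_0$ and $\lambda_0\ge\delta^{-3}$, set
\[
T_0=\delta^{1/2}\lambda_0^{3/2}\ge\lambda_0/\delta,\qquad \lambda(t)=\lambda_0\,\mathfrak l\Big(\frac{t-t_0}{T_0}\Big),\qquad \ell(t)=\lambda(t)^{1/2}.
\]
Then $|\lambda'|\lesssim\delta$. By scaling, $\mathcal E=\lambda^{-2}+\delta|\lambda''|+\lambda'^2\lambda^{-3/2}$ satisfies
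\begin{equation}\label{eq:loss}
\int_\R\mathcal E\,dt\lesssim T_0\lambda_0^{-2}+(\delta\lambda_0+\lambda_0^{1/2})T_0^{-1}\lesssim\delta^{1/2}\lambda_0^{-1/2}.
\end{equation}
Write $[F](t,x)=\iint K(s,z)F(t+s\ell(t),x+z\ell(t))\,dsdz$. For $b\in\R$ and $|c|\le\frac14$ define
\[
G(t,a)=[\Psi](t,b+ct+a\lambda(t))-\lambda(t)h(a),\qquad g(t)=\max_{a\in\R}G(t,a).
\]
If $a$ is a maximizer, we call $x_1=b+ct+a\lambda$ a \emph{wall}. At a wall $h'(a)=[\Psi_x](t,x_1)$. Hence $|a|\le3\delta$ and
\begin{equation}\label{eq:gPsi}
g(t)=\Psi(t,b+ct)+O(\lambda(t)).
\end{equation}

\begin{lemma}\label{lem:convex}
The distribution $g''$ is a measure with nonnegative singular part. For almost every $t$ and every wall $x_1$, with $v=c+a\lambda'$,
\[
g''(t)\ge\tfrac14[(\phi_x+v\phi_t)^2](t,x_1)-C\mathcal E(t).
\]
\end{lemma}
\begin{proof}
Comparing $G(t,a)$ with $G(t,a\pm r/\lambda)$ gives
\[
\int(r-|x-x_1|)_+[e](t,x)\,dx\le\frac{r^2}\lambda\sup_{|a'-a|\le r/\lambda}h''(a').
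\]
Take $r=7\ell$. By finite speed of propagation the left side is at least $\ell m$, where $m=\int_{|x-x_1|\le4\ell}e(t,x)dx$. So $m\le49/(\delta\ell)\le49\delta^{1/2}$, which forces $|y(t)-x_1|\ge4\ell-1$.

By Lemma \ref{lem:mod}, it follows that $|[\Psi_x](t,x_1)|\ge E/2-C\delta^2$, and hence $|a|\ge2\delta$. Since $r/\lambda<\delta$, the supremum above equals $1$. We conclude that in fact $m\le49/\ell$, and so $[e](t,x_1)\lesssim\ell^{-2}$.

Now differentiate $G$ twice in $t$ with $a$ fixed. The curve $t\mapsto(t+s\ell,b+ct+a\lambda+z\ell)$ has velocity $(V_0,V_1)=(1+s\ell',v+z\ell')$, where $|\ell'|\le1/\ell$. Its acceleration and $\lambda''h(a)$ are $O(\mathcal E)$. The remaining term is the average of \eqref{eq:hess}. There we use
\[
(V_0\phi_x+V_1\phi_t)^2\ge\tfrac12(\phi_x+v\phi_t)^2-C\ell^{-2}e,
\]
and Lemma \ref{lem:stress} with $\zeta=\zeta_0\sqrt{V_0^2-V_1^2}$ rescaled by $\ell$. Both errors are $O(\ell^{-4})=O(\lambda^{-2})$. So $\partial_t^2G(t,a)$ obeys the stated lower bound.

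Finally, $g$ is the maximum of a compact family of $C^2$ functions, so it is locally semiconvex. Wherever it is twice differentiable, $g''\ge\partial_t^2G(t,a)$ for every maximizer $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vel}]
First take $t_0=b=0$. By Lemma \ref{lem:convex}, $g'+C\int_0^t\mathcal E$ is nondecreasing. By \eqref{eq:loss} and \eqref{eq:gPsi}, $\Psi(t,ct)/t$ therefore has a finite limit $\Psi_\infty(c)$ for each $|c|\le\frac14$.

Taking second derivatives in $c$, the measures $te(t,ct)dc$ converge weakly on $(-\frac14,\frac14)$ to a measure of mass at most $E$. Every limit point of $y(t)/t$ is $O(\delta)$, and is an atom of this measure of mass at least $E-C\delta^2$. So there is only one limit point $c_+$.

Now fix $\lambda_0$, take $c=c_+$, and let $t_0\to\infty$ with $b+c_+t_0-y(t_0)$ bounded. Then $b=o(t_0)$, and $g(t)=t\Psi_\infty(c_+)+o(t_0)$ uniformly on $[0,2t_0]$. Compare $g'(t)$ with the difference quotients of $g$ on $[0,t]$ and $[t,2t_0]$. Lemma \ref{lem:convex} and \eqref{eq:loss} give, at late times,
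\begin{equation}\label{eq:slope}
|g'(t)-\Psi_\infty(c_+)|\lesssim\delta^{1/2}\lambda_0^{-1/2}\qquad\text{for }|t-t_0|\le T_0 .
\end{equation}

Choose $\lambda_0=T^{3/4}$, so that $T_0\ge T$. By \eqref{eq:gPsi} and \eqref{eq:slope},
\[
\Psi(t_0+T,x+c_+T)-\Psi(t_0,x)=T\Psi_\infty(c_+)+O(T^{3/4})\qquad\text{for }|x-y(t_0)|\le T.
\]
Between the points $y(t_0)$ and $y(t_0+T)-c_+T$, at distance at least $1$ from both, the $x$-derivative of the left side has constant sign and modulus $\gtrsim1$. So these points are $O(T^{3/4})$ apart.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vir}]
Take $c=c_+$ and let $\lambda_0$ be the given $\lambda$. For $|t-t_0|\le2A\lambda\le T_0$ we have $\lambda(t)=\lambda$ and $v=c_+$. Let $F=(\phi_x+c_+\phi_t)^2$, and let $M(t,b)$ be the largest value of $[F]$ at a wall. By Lemma \ref{lem:convex} and \eqref{eq:slope},
\begin{equation}\label{eq:Mb}
\int_{|t-t_0|\le2A\lambda}M(t,b)\,dt\lesssim\delta^{1/2}\lambda^{-1/2}.
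\end{equation}

Call $(t,x)$ \emph{regular} if $\int_{|x'-x|\le r}[e](t,x')dx'\le r/(2\lambda)$ for $0<r\le6\delta\lambda$. Define $a(x)$ by $h'(a)=[\Psi_x](t,x)$, and put $b(x)=x-c_+t-\lambda a(x)$. Suppose $(t,x)$ is regular and $b=b(x)$. Since $h''\ge1$, the derivative $\partial_aG$ is positive on $[-3\delta,a(x))$ and negative on $(a(x),3\delta]$. So $x$ is the only wall.

Thus the Lipschitz map $x\mapsto b(x)$ is injective on regular points, and there $b'\ge1-\lambda[e]\ge\frac12$. Integrate \eqref{eq:Mb} over $|b+c_+t_0-x_0|\le3A\lambda$ and change variables. We find that the integral of $[F]$ over the regular points with $|t-t_0|,|x-x_0|\le2A\lambda$ is $O(\delta^{1/2}\lambda^{1/2})$.

It remains to see that $(t',x')$ is regular if $(t,x)\in\mathcal G_\lambda$ and $|t'-t|,|x'-x|\le\ell$; the proposition then follows from Fubini's theorem. For $\ell\le r\le6\delta\lambda$, finite speed of propagation gives
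\[
\int_{|x''-x'|\le r}[e](t',x'')dx''\le\int_{|x''-x|\le r+4\ell}e(t,x'')dx''\le5c_*r/\lambda .
\]
In the same way $[e](t',x'')\lesssim c_*/\lambda$ for $|x''-x'|\le\ell$, which covers $r\le\ell$. It suffices to take $c_*$ small.
\end{proof}

\section{Technical estimates}

A weight $\Lambda>0$ is \emph{temperate} if $\Lambda(x)\lesssim\langle x-x'\rangle^4\Lambda(x')$. A symbol $m$ of order $0$ has a kernel which decays rapidly away from the origin. So $m(D)$ is bounded on $L^2(\Lambda^2dx)$ for temperate $\Lambda$. It is also \emph{quasi-local}: between sets at distance $\gtrsim R$ it has norm $\ngl$. We use these facts freely.

We also use the Strichartz estimate
\begin{equation}\label{eq:str}
\|\omega^{-1}e^{-it\omega}f\|_{L^4_tL^\infty_x}\lesssim\|f\|_{L^2}.
\end{equation}
Indeed, at frequency $2^j$ the kernel of $e^{-it\omega}$ is $O(2^{3j/2}|t|^{-1/2})$, so the $TT^*$ argument loses only $2^{3j/4}$.

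\begin{lemma}\label{lem:prop}
Let $m$ be a symbol of order $0$ supported in $[\kappa,\infty)$, and let $\nu_0=\frac12\omega'(\kappa)$. If $z$ does not lie between $\nu_0t$ and $2t$, the kernel of $e^{-it\omega}m(D)$ at $z$ is $O((|z|+|t|)^{-M})$ for every $M\ge2$.
\end{lemma}
\begin{proof}
On the support of $m$ we have $|z-t\omega'(\xi)|\gtrsim|z|+|t|$. Integrate by parts $M$ times.
\end{proof}

Next we remove the quadratic term from \eqref{eq:U}. Write $f^+=f$, $f^-=\overline f$, and $(\omega_1,\omega_2,\omega_3)=(\omega(\xi),\omega(\eta),\omega(\xi+\eta))$. Let $B(f,g)=\sum_{\iota_1,\iota_2=\pm}B_\iota(f^{\iota_1},g^{\iota_2})$, where $B_\iota$ is the bilinear multiplier with symbol
\[
\frac{3\iota_1\iota_2}{2i\,\omega_1\omega_2(\omega_3-\iota_1\omega_1-\iota_2\omega_2)}
=-\frac{3\iota_1\iota_2}{16i}\,\frac{\omega_3+\iota_1\omega_1+\iota_2\omega_2}{\xi^2+\xi\eta+\eta^2+3}\Big(\frac{\xi\eta-2}{\omega_1\omega_2}+\iota_1\iota_2\Big).
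\]
Then
\begin{equation}\label{eq:nf}
(\partial_t+i\omega)\big(U-B(U,U)\big)=C(U)+\mathcal R,
\end{equation}
with $C(U)=-2u^3-B(\mathcal N(u),U)-B(U,\mathcal N(u))$ and $\mathcal R=\mathfrak r-B(\mathfrak r,U)-B(U,\mathfrak r)$.

\begin{lemma}\label{lem:B}
Let $\|\cdot\|_j$ be the norm of $L^2(j,j+1)$. For every $M$,
\[
\|B(f,g)\|_j\lesssim\sum_{k,l\in\mathbb Z}\langle j-k\rangle^{-M}\langle j-l\rangle^{-M}\|f\|_k\|g\|_l .
\]
\end{lemma}
\begin{proof}
The symbols and all their derivatives are $O((1+|\xi|+|\eta|)^{-1})$. By Cauchy--Schwarz on the lines $\xi+\eta=\text{const}$, each of them defines a bounded map $L^2\times L^2\to L^2$. Let $x,x_1,x_2$ be the output and input variables, restricted to the three unit intervals. Expand the powers of $j-k=(x-x_1)-(x-j)+(x_1-k)$, and likewise of $j-l$. Multiplying the kernel by $x-x_1$ or $x-x_2$ differentiates the symbol, and the other factors are bounded.
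\end{proof}

\section{Second virial estimate}

Let $T\ge R$ be a fixed power of $1/\delta$, and let $I$ be a time interval of length $O(T)$. In this section all time norms are over $I$. Set
\[
\rho^2=\langle\cdot\rangle^{-2}*|\omega^{-1}U|^2,\qquad \vartheta(x)=\langle(x-x_0)/T\rangle^{-1}.
\]
Then $\rho\lesssim\delta$, and $|(1-P_\kappa)\,m(D)U|\lesssim\rho$ for every $\kappa$ and every smooth $m$. The next lemma says that a fast wave interacts weakly with the slow part of the solution, however that part moves.

\begin{lemma}\label{lem:vir2}
For each $\kappa$ there is $\kappa'\le\kappa/8$ such that the following holds. Let $\mu(t)>0$ and $\Lambda=\vartheta\rho+\mu$. Assume
\begin{equation}\label{eq:hyp}
\|\mu\|_{L^2}\lesssim\eps,\qquad \sup_{t\in I}\|\vartheta\,\partial_xP_{\kappa'}u\|_{L^2(|x-y(t)|\ge R)}\lesssim\eps T^{-1/4}.
\end{equation}
Let $(\partial_t+i\omega)V=F$, where $V$ has spatial spectrum in $[\kappa,\infty)$, or in $(-\infty,-\kappa]$. Then for any $t_1\in I$
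\begin{equation}\label{eq:vir2}
\|V\|_{L^\infty L^2}+\|\omega^{-1}V\|_{L^4L^\infty}+\eps^{-1}\|\Lambda V\|_{L^2L^2}\lesssim\|V(t_1)\|_{L^2}+\eps\|\Lambda^{-1}F\|_{L^2L^2}.
\end{equation}
If $F=0$ and $r\ge1$, then also $\iint_{|x-y(t)|\le r}|V|^2\lesssim r\|V(t_1)\|_{L^2}^2$.
\end{lemma}
\begin{proof}
By reflection we may take the spectrum in $[\kappa,\infty)$. Let $v=i\omega^{-1}V$ and $\mathsf k(x)=\kappa'\langle\kappa'x\rangle^{-2}$. Define
\[
\mathsf e=\tfrac12\mathsf k*(|V|^2+|v_x|^2+4|v|^2),\qquad \mathsf p=-\mathsf k*\Re(V\overline{v_x}),\qquad \mathsf q=\mathsf e-\mathsf p .
\]
We claim that there is $\nu=\nu(\kappa)>0$ such that, for all small $\kappa'$,
\begin{equation}\label{eq:dens}
\mathsf e\sim\mathsf k*|V|^2,\qquad \mathsf p\ge\nu\mathsf e,\qquad 0\le\mathsf q\le\mathsf e,\qquad \mathsf q\lesssim\|v(t)\|_{L^\infty}^2 .
\end{equation}
The first relation is weighted boundedness. On the spectrum of $V$ we have $-v_x=m(D)V$ with $m=\xi/\omega$. Extend $m$ to $\R$ so that $m\ge\nu_0$ and $m-1$ has order $-2$. By Schur's test, commuting $m(D)$ with a translate of $\mathsf k^{1/2}$ costs a relative error $O(\kappa')$. This gives the second relation. Finally $\mathsf q=\frac12\mathsf k*(|V+v_x|^2+4|v|^2)$, and $V+v_x=-4i(\omega+D)^{-1}v$. This gives the last two.

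The weights $\Lambda^{\pm1}$ are temperate. So $\mathsf e_t+\mathsf p_x$, which is bilinear in $F$ and $V$, has $L^1_{t,x}$ norm $\lesssim\|\Lambda^{-1}F\|_{L^2L^2}\|\Lambda V\|_{L^2L^2}$. Hence, for a bounded multiplier $S$,
\[
\Big|\iint S_x\mathsf p+S_t\mathsf e\Big|\lesssim\|S\|_{L^\infty}Z,\qquad Z:=\|V\|^2_{L^\infty L^2}+\|\Lambda^{-1}F\|_{L^2L^2}\|\Lambda V\|_{L^2L^2}.
\]
First let $S$ be $x-y(t)$ truncated at $\pm r$. Since $|\dot y|\le\nu/2$, we get
\begin{equation}\label{eq:kato}
\iint_{|x-y|\le r}\mathsf e\lesssim rZ .
\end{equation}
This proves the last assertion of the lemma.

Next let $\theta=1-\chi((x-y)/R)$ and $S=\vartheta^2\theta\,\big(\Psi_x-\frac E2\operatorname{sgn}(x-y)\big)$. The last factor is $O(\delta^2)$ on the support of $\theta$. By \eqref{eq:kato} and $|I|\lesssim T$, the terms in which $\vartheta^2\theta$ is differentiated are $O(\delta^2Z)$. Since $e\mathsf p-p\mathsf e=(e-p)\mathsf p-p\mathsf q$, we obtain
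\[
\iint\vartheta^2\theta\big((e-p)\mathsf p-p\mathsf q\big)\lesssim\delta^2Z .
\]
Put $\mathsf n=(u_2+u_x)^2+u^2$. On the support of $\theta$, up to errors $O(e^{-|x-y|})$, we have $e-p\ge\mathsf n/4$ and $p\le\nu\mathsf n/8+C_\nu u_x^2$. Moreover $\iint(1-\theta)\mathsf n\mathsf e\lesssim\delta^2RZ$, by \eqref{eq:kato} and because $\mathsf e$ is temperate. Therefore
\[
\iint\vartheta^2\mathsf n\mathsf e\le C\delta^2RZ+C_\kappa\iint\vartheta^2\theta u_x^2\mathsf q ,
\]
where $C_\kappa$ does not depend on $\kappa'$.

Split $u_x=\partial_x(1-P_{\kappa'})u+\partial_xP_{\kappa'}u$. The weight $\vartheta^2\mathsf e$ is temperate on the scale $1/\kappa'$, with an absolute constant. So the first part contributes at most $C'_\kappa\kappa'^2\iint\vartheta^2u^2\mathsf e$, which we absorb by fixing $\kappa'$ small. By \eqref{eq:hyp} and \eqref{eq:dens}, the second part contributes
\[
\lesssim\eps^2T^{-1/2}\|v\|^2_{L^2L^\infty}\lesssim\eps^2\|v\|^2_{L^4L^\infty}.
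\]

Since $\omega^{-1}u_2=\omega^{-1}(u_2+u_x)-\partial_x\omega^{-1}u$, we have $\rho^2\lesssim\mathsf k*\mathsf n$. Hence $\vartheta^2\rho^2\lesssim\mathsf k*(\vartheta^2\mathsf n)+\delta^2T^{-2}$. Using also $\|\mu\|_{L^2}\lesssim\eps$, we arrive at
\begin{equation}\label{eq:LV}
\|\Lambda V\|_{L^2L^2}^2\lesssim\eps^2\big(Z+\|\omega^{-1}V\|_{L^4L^\infty}^2\big).
\end{equation}

For $F=0$, \eqref{eq:LV} and \eqref{eq:str} prove \eqref{eq:vir2}. For general $F$, the dual of this free estimate bounds the first term of \eqref{eq:vir2}. Composed with \eqref{eq:str}, it bounds the untruncated Duhamel integral from $L^2_t$ to $L^4_t$. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L^p_t$ to $L^q_t$, with Banach space values and $p<q$, stays bounded when its kernel is restricted to $s<t$ or to $s>t$. This bounds the second term. The third then follows from \eqref{eq:LV}.
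\end{proof}

\section{Proof of Proposition \ref{prop:rad}}

For $T,A\ge1$ put
\begin{gather*}
\Omega_A=\{(t,x):\ |t-t_0|\le AT,\ |x-x_0|\le AT,\ |x-y(t)|\ge R/A\},\\
\|f\|_A=\|1_{\Omega_A}f\|_{L^\infty L^2}+\|1_{\Omega_A}\omega^{-1}f\|_{L^4L^\infty}+\|1_{\Omega_A}\rho f\|_{L^2L^2}.
\end{gather*}
We prove by induction on $n\ge0$ that, for $T=\delta^{-n/100}$ and all $\kappa$ and $A$, at late times
\begin{equation}\label{eq:ind}
\|P_\kappa U\|_A\lesssim\delta^{1/4}T^{-1/4}.
\end{equation}
By quasi-locality this implies the proposition. For $n=0$ it follows from $\|U\|_{L^2}\lesssim\delta$.

Assume \eqref{eq:ind} for $n-1$. Cover $\Omega_A$ by $O(\delta^{-2/100})$ regions of the previous scale. Since $\frac14-\frac2{100}-\frac1{400}>\frac15$, we get
\begin{equation}\label{eq:weak}
\|P_\kappa U\|_A\lesssim\eps T^{-1/4}\qquad\text{for all }\kappa,A .
\end{equation}
We must improve $\eps$ to $\delta^{1/4}$. Note that $\eps^2\log(1/\delta)\ll\delta^{1/4}$.

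By the symmetry $\phi\mapsto-\phi(t,-x)$, it suffices to work in $\Omega_A^+=\Omega_A\cap\{x>y(t)\}$. We treat $P_\kappa^+U$. The proof for $P^-_\kappa U$ is the same with the direction of time reversed.

\medskip\noindent\emph{Step 1: the nonlinear terms.}
Fix $\kappa$ and $A$, and take $\kappa'$ from Lemma \ref{lem:vir2}. Let $U^f=P_{\kappa'}U$ and $U^s=U-U^f$, and define $u^f,u^s$ likewise. Put
\[
I=\{|t-t_0|\le20AT\},\qquad \mu(t)=\|1_{\Omega_{20A}}\omega^{-1}U^f(t)\|_{L^\infty}+\eps T^{-1/2}.
\]
The first condition in \eqref{eq:hyp} follows from \eqref{eq:weak}. For the second, apply \eqref{eq:weak} at the base points $x_0+jT$ with $|j|\le T$, and use $\vartheta\lesssim1/T$ on the remaining region. So Lemma \ref{lem:vir2} is available. Moreover $|u|+|u^s|+|U^s|\lesssim\Lambda$ on $\Omega_{20A}$.

Set $\mathcal B=B(U,U)-B(U^s,U^s)$ and $\mathcal C=C(U)-C(U^s)$. The subtracted terms have spectrum in $[-8\kappa',8\kappa']$. So \eqref{eq:nf} gives
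\begin{equation}\label{eq:fast}
(\partial_t+i\omega)P_\kappa^+(U-\mathcal B)=P_\kappa^+(\mathcal C+\mathcal R).
\end{equation}
The functions $\mathcal B,\mathcal C,\mathcal R$ are $O(\delta)$ in $L^\infty L^2$, and $\mathcal R$ is negligible in $\Omega^+_{10A}$. We claim that
\begin{gather}
\|1_{\Omega_{10A}}\mathcal B\|_{L^\infty L^2\cap L^4L^2}+\|1_{\Omega_{10A}}\rho\mathcal B\|_{L^2L^2}\lesssim\eps^2T^{-1/4},\label{eq:Bb}\\
\|1_{\Omega_{10A}}\Lambda^{-1}\mathcal C\|_{L^2L^2}\lesssim\eps T^{-1/4}.\label{eq:Cb}
\end{gather}
By Lemma \ref{lem:B}, we may restrict all inputs to $\Omega_{20A}$ at negligible cost, and move temperate weights between inputs and output.

By \eqref{eq:weak}, the term $B(U^f,U^f)$ is $O(\eps^2T^{-1/2})$ in $L^\infty L^2$, hence $O(\eps^2T^{-1/4})$ in $L^4L^2$. The mixed terms are $O(\delta\eps T^{-1/4})$ in $L^\infty L^2$. Since $|U^s|\lesssim\rho$, they are $O(\eps T^{-1/4})$ in $L^2L^2$. By interpolation they are $O(\delta^{1/2}\eps T^{-1/4})$ in $L^4L^2$. With the weight $\rho$, every term is $O(\delta\eps T^{-1/4})$ in $L^2L^2$. This proves \eqref{eq:Bb}.

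Up to the order of the arguments and constant factors, the terms of $\mathcal C$ are
\[
u^3-(u^s)^3,\qquad B(\mathcal N(u),U^f),\qquad B(\mathcal N(u)-\mathcal N(u^s),U^s).
\]
On $\Omega_{20A}$ we have $|u^3-(u^s)^3|\lesssim\Lambda^2|u^f|$, $|\mathcal N(u)|\lesssim\Lambda^2$ and $|\mathcal N(u)-\mathcal N(u^s)|\lesssim\Lambda|u^f|$. So the left side of \eqref{eq:Cb} is bounded by $\|1_{\Omega_{20A}}\Lambda(|U^f|+|u^f|)\|_{L^2L^2}+\ngl$. Now \eqref{eq:Cb} follows from \eqref{eq:weak} and $\|\mu\|_{L^2}\lesssim\eps$.

\medskip\noindent\emph{Step 2: the $L^\infty L^2$ norm.}
If $T\le\delta^{-3}$, then $\|U\|_{L^2}\lesssim\delta\le\delta^{1/4}T^{-1/4}$. So let $T\ge\delta^{-3}$. Fix $|t_1-t_0|\le AT$, and a function $g$ with $\|g\|_{L^2}=1$ supported in the slice of $\Omega_A^+$ at time $t_1$. Put
\[
V(t)=e^{-i(t-t_1)\omega}P_\kappa^+g,\qquad t_1\le t\le t_1+T .
\]
By Lemma \ref{lem:prop} and $|\dot y|<\nu_0$, this wave moves away from the kink. Thus $V$, and its images under multipliers of order $0$, are negligible outside $\Omega^+_{4A}$. By \eqref{eq:fast}--\eqref{eq:Cb} and $\|\Lambda V\|_{L^2L^2}\lesssim\eps$,
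\[
\langle U(t),V(t)\rangle=\langle P_\kappa^+U(t_1),g\rangle+O(\eps^2T^{-1/4}).
\]

Let $\mathfrak h=u_x+c_+u_2$. Then $\mathfrak h=m_-(D)U+m_+(D)\overline U$, where $m_\pm=\frac12(c_+\pm\xi/\omega)$. Since $c_+=O(\delta)$, we can define $\widetilde V=m_-^{-1}V$ and $V_1=\omega^{-1}m_+\widetilde V$. By \eqref{eq:U},
\[
\langle\mathfrak h,\widetilde V\rangle-\langle U,V\rangle=\langle\overline U,\omega V_1\rangle=\frac1{2i}\Big(\frac d{dt}\langle\overline U,V_1\rangle-\langle\mathcal N(u)-\mathcal N(u^s)+\overline{\mathfrak r},V_1\rangle\Big).
\]
The time average of the right side is $O(\delta T^{-1}+\delta\eps T^{-1/4})$. Also $\widetilde V=P_{\kappa'}\widetilde V$. With $\Omega=\Omega^+_{4A}\cap\{t_1\le t\le t_1+T\}$ we conclude that
\begin{equation}\label{eq:dual}
|\langle P_\kappa^+U(t_1),g\rangle|\lesssim\frac1T\iint_\Omega|P_{\kappa'}\mathfrak h|\,|\widetilde V|+\eps^2T^{-1/4}.
\end{equation}

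Let $\mathcal G^\circ$ be the set of $(t,x)$ such that $\{t\}\times[x-T^{1/2},x+T^{1/2}]\subset\mathcal G_T$. In $\Omega_{5A}$ we have $\mathfrak h=\phi_x+c_+\phi_t+\ngl$. So quasi-locality and Proposition \ref{prop:vir}, with $\lambda=T$, give
\[
\|P_{\kappa'}\mathfrak h\|_{L^2(\Omega\cap\mathcal G^\circ)}\lesssim\delta^{1/4}T^{1/4}.
\]
Since $\|\widetilde V\|_{L^2(\Omega)}\lesssim T^{1/2}$, this set contributes $O(\delta^{1/4}T^{-1/4})$ to \eqref{eq:dual}.

For the complement we claim that
\begin{equation}\label{eq:bad}
\iint_{\Omega\setminus\mathcal G^\circ}|\widetilde V|^2\lesssim\eps^2T\log T .
\end{equation}
The strip $|x-y|\le60\delta T$ contributes $O(\delta T)$, by the last assertion of Lemma \ref{lem:vir2}. At any other point of $\Omega\setminus\mathcal G^\circ$ there is a dyadic $r\in[T^{1/2},28\delta T]$ with $\int_{|s|\le r}e(t,x+s)ds\gtrsim r/T$. This segment lies in $\Omega_{5A}$. By \eqref{eq:weak}, the kink and $P_{\kappa'}\mathbf u$ contribute only $O(\eps^2T^{-1/2})\ll r/T$ to its energy. Hence $\int_{|s|\le r}\rho^2(t,x+s)ds\gtrsim r/T$. These points therefore contribute at most a constant times
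\[
\sum_r\frac Tr\int_{|s|\le r}\iint_\Omega\rho^2(t,x+s)|\widetilde V(t,x)|^2\,dxdt\,ds\lesssim\eps^2T\log T,
\]
where we applied \eqref{eq:vir2} to translates of $\widetilde V$. This proves \eqref{eq:bad}.

By \eqref{eq:weak}, $\|P_{\kappa'}\mathfrak h\|_{L^2(\Omega)}\lesssim\eps T^{1/4}$. So $\Omega\setminus\mathcal G^\circ$ contributes $O(\eps^2T^{-1/4}\log^{1/2}T)$ to \eqref{eq:dual}. We have proved
\begin{equation}\label{eq:Linf}
\|1_{\Omega_A}P_\kappa U\|_{L^\infty L^2}\lesssim\delta^{1/4}T^{-1/4}\qquad\text{for all }\kappa,A .
\end{equation}

\medskip\noindent\emph{Step 3: the other two norms.}
Now let $t_1=t_0+AT$, and let $V$ solve, backward in time,
\[
(\partial_t+i\omega)V=P_\kappa^+1_{\Omega^+_{10A}}\mathcal C,\qquad V(t_1)=P_\kappa^+1_{\Omega_{10A}^+}(P_{\kappa/2}U-\mathcal B)(t_1).
\]
By \eqref{eq:vir2}, \eqref{eq:Bb}, \eqref{eq:Cb} and \eqref{eq:Linf}, we have $\|V\|_A\lesssim\delta^{1/4}T^{-1/4}$.

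Up to a negligible term, $P_\kappa^+(U-\mathcal B)-V$ is generated by data and sources outside $\Omega^+_{10A}$. Let $(t,x)\in\Omega_A^+$ and $t\le s\le t_1$. Then the interval $x+[\nu_0(s-t),2(s-t)]$ is at distance $\gtrsim R$ from the complement of the slice of $\Omega_{10A}^+$ at time $s$. By Lemma \ref{lem:prop}, the difference and its image under $\omega^{-1}$ are negligible on $\Omega_A^+$.

Finally, \eqref{eq:Bb}, quasi-locality and Sobolev's inequality give $\|P_\kappa^+\mathcal B\|_A\lesssim\eps^2T^{-1/4}$. This proves \eqref{eq:ind} and the proposition.\qed

\section{Proof of Proposition \ref{prop:FGR}: the Fermi Golden Rule}

The function $w$ in \eqref{eq:w} solves
\begin{equation}\label{eq:weq}
(\partial_t^2+L_1)w=f:=-6Hw^2-2w^3,\qquad |w|\lesssim\eps^4\quad\text{for }|t|,|x|\le1/\eps .
\end{equation}
A hat denotes the Fourier transform in $t$. We first restate Proposition \ref{prop:rad} in this frame.

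\begin{lemma}\label{lem:trace}
Let $\Theta$ be supported in $\{|t|\le1/\eps,\ 2R\le|x|\le1/\eps\}$, with $|\nabla^j\Theta|\lesssim R^{-j}$ for all $j$. Then for every $\kappa$
\[
\int_{\tau^2\ge4+\kappa^2}\Big|\int\widehat{\Theta w}(\tau,x)e^{\pm ik(\tau)x}dx\Big|^2d\tau=\ngl .
\]
\end{lemma}
\begin{proof}
In the coordinates of Proposition \ref{prop:rad}, $\Theta w=\Theta(1-P_{\kappa/8})u+\ngl$ in $L^2_{t,x}$. So its space-time Fourier transform is negligible in $L^2$ where the spatial frequency has modulus at least $3\kappa/8$. In the present variables that frequency is $\gamma(\xi-c\tau)$. Since $c=O(\delta)$, this region contains $\{k(\tau)\ge\kappa,\ |\xi\pm k(\tau)|\le\kappa/2\}$. The same applies to $\eps x\Theta$. Conclude by Sobolev's inequality in $\xi$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $10R\le r\le R^{3/2}$, $r_1=r\log^2\delta$ and $1/(A\eps)\le S\le1/\eps$. Put $a=\|w\|_{L^2(|t|\le S,\,|x|\le r_1)}$. Then
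\[
\|w\|_{L^2(|t|\le S/4,\,|x|\le r)}\lesssim r^3\eps^{1/2}a+\ngl .
\]
\end{lemma}

We have $r^3\eps^{1/2}\le\delta^{1/20}$. Apply the lemma $n$ times, starting from $S=1/\eps$ and $r_1=10R\log^{2n}\delta$. This bounds $\|w\|_{L^2(|t|,|x|\le10R)}$ by $O(\delta^{n/20})$, and so proves Proposition \ref{prop:FGR}.

\begin{proof}[Proof of Lemma \ref{lem:step}]
Let $\kappa$ be a small absolute constant, fixed in Step 3, and let $\widetilde w=\chi(4t/S)w$. Write $\mathsf w$ for the Fourier transform of $\widetilde w$ in $t$. By \eqref{eq:weq},
\[
(L_1-\tau^2)\mathsf w=\mathsf h,\qquad \|\langle\tau\rangle^{-1}\mathsf h\|_{L^2(\R\times[-r_1,r_1])}\lesssim\eps a .
\]

\noindent\emph{Step 1: only two frequencies remain.}
We show that, in $L^2(\R\times[-2r,2r])$,
\begin{equation}\label{eq:dec}
\widetilde w=2\Re(w_1+w_2)+O(r^2\eps a)+\ngl ,
\end{equation}
where
\[
w_1=\beta(t)Y,\qquad \widehat w_2=\widehat\alpha_0(\tau)\varphi_0(\tau)+\widehat\alpha_1(\tau)\varphi_1(\tau).
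\]
Here $\widehat\beta$ is supported in $|\tau-\sqrt3|\le\kappa^2$, and $\widehat\alpha_0,\widehat\alpha_1$ are supported in $\Sigma=\{\tau>0:-r^{-2}\le\tau^2-4\le\kappa^2\}$. Since $w$ is real, it suffices to consider $\tau\ge0$.

(a) Let $\tau^2\ge4+\kappa^2$. We represent $\chi(x/2r)\mathsf w$ by the Green function built from $\psi_{\pm ik}$. Their Wronskian has modulus $2k(k^2+1)(k^2+4)$, so the Green function is $O(\langle\tau\rangle^{-1})$. Hence $\mathsf h$ contributes $O(r\eps a)$. The commutator $[L_1,\chi(x/2r)]\mathsf w$ is supported in $2r\le|x|\le4r$, where $\psi_{\pm ik}$ are plane waves up to a relative error $O(e^{-r})$. After one integration by parts, its contribution is negligible by Lemma \ref{lem:trace}.

(b) Let $\tau^2\le4-r^{-2}$. We decompose $\chi(2x/r_1)\mathsf w$ along $H'$, $Y$ and the continuous spectral projection $\Pi_c$ of $L_1$. By \eqref{eq:darboux},
\[
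(L_1-\tau^2)^{-1}\Pi_c=\mathcal D\big[L_D(L_D-3)(L_D-\tau^2)\big]^{-1}\mathcal D^* .
\]
This operator has norm at most $r^2$. Its kernel and the first derivatives of the kernel are $O(re^{-|x-x'|/r})$. So the commutator with the cutoff has a negligible effect on $|x|\le2r$, and the continuous component is $O(r^2\eps a)+\ngl$ there.

The coefficient of $Y$, multiplied by $3-\tau^2$, is $O(\eps a)+\ngl$ in $L^2$. We define $\widehat\beta$ as the restriction of this coefficient to $|\tau-\sqrt3|\le\kappa^2$.

For the coefficient of $H'$, let $\pi_0(t)=\int wH'dx$. Then $\ddot\pi_0=\int fH'dx$, and \eqref{eq:orth} gives
\[
\|\pi_0\|_{L^2(-S,S)}\lesssim S^2\|\ddot\pi_0\|_{L^2(-S,S)}\lesssim\eps^2a+\ngl .
\]

(c) Let $\tau\in\Sigma$. Choose $\widehat\alpha_0,\widehat\alpha_1$ so that $\widehat w_2$ and $\mathsf w$ have the same Cauchy data at $x=0$. For $|x|\le2r$ we have $|\varphi_0|\lesssim1$ and $|\varphi_1|\lesssim r$. Variation of constants bounds the difference by $O(r^2\eps a)$.

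This proves \eqref{eq:dec}. By Plancherel's theorem, $w_1$ and $w_2$ are $O(a)+\ngl$ in $L^2(\R\times[-2r,2r])$.

\medskip\noindent\emph{Step 2: the second harmonics are small.}
Let $\tau_*\in\{2\sqrt3,4\}$ and $b(\tau)=\chi(20(\tau-\tau_*))$. Define
\begin{gather*}
v(t,x)=\frac1{2\pi}\int b(\tau)e^{i\tau t}\psi_{\pm ik(\tau)}(x)\,d\tau,\\
\Phi^\pm[F](t)=\iint\chi(x/r)H(x)F(s,x)v(t-s,x)\,dsdx .
\end{gather*}
Then $(\partial_t^2+L_1)v=0$, and $|v|+|\nabla v|\lesssim\langle t/r\rangle^{-M}$ for $|x|\le2r$ and every $M$. In particular
\begin{equation}\label{eq:Phi}
\|\Phi^\pm[F]\|_{L^1}\lesssim r\|F\|_{L^1(\R\times[-2r,2r])}.
\end{equation}

Let $\theta(s)$ be a cutoff on the scale $S$, supported in $|s|\le S$ and equal to $1$ for $|s|\le3S/4$. For $|t|\le S/2$, test \eqref{eq:weq} against $\theta(s)\chi(x/r)v(t-s,x)$. The terms with derivatives of $\theta$ are negligible by the decay of $v$. Those with derivatives of $\chi$ are negligible by Lemma \ref{lem:trace}. Thus
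\[
\iint\theta(s)\chi(x/r)(6Hw^2+2w^3)(s,x)\,v(t-s,x)\,dsdx=\ngl .
\]
Multiply by $\chi(4t/S)^2$, and use $|\chi(4t/S)^2\theta(s)-\chi(4s/S)^2|\lesssim\eps|t-s|\theta(s)$. Integrating in $t$ gives $\|\Phi^\pm[\widetilde w^2]\|_{L^1}\lesssim r^2\eps a^2+\ngl$.

Now insert \eqref{eq:dec} and use \eqref{eq:Phi}. In the square of $2\Re(w_1+w_2)$, only one term has spectrum meeting the support of $b$. It is $w_1^2$ if $\tau_*=2\sqrt3$, and $w_2^2$ if $\tau_*=4$. For the corresponding $j$,
\begin{equation}\label{eq:second}
\|\Phi^\pm[w_j^2]\|_{L^1}\lesssim r^3\eps a^2+\ngl .
\end{equation}

\medskip\noindent\emph{Step 3: the Fermi Golden Rule.}
The function $\Phi^\pm[w_2^2]$ is a sum of bilinear multipliers in time applied to $(\alpha_j,\alpha_l)$, with symbols
\[
\int\chi(x/r)H\varphi_j(\tau_1)\varphi_l(\tau_2)\psi_{\pm ik(\tau_1+\tau_2)}dx .
\]
For complex $\tau_1,\tau_2$ within $r^{-2}$ of $\Sigma$, the three exponents $z$ have real parts $O(1/r)$. By Lemma \ref{lem:fp}, and Cauchy's estimates for the divided differences in $\varphi_1$, these symbols differ there from $\Gamma^\pm_{jl}$ by $\ngl$. After a smooth cutoff on the scale $r^{-2}$, the difference has a Fourier transform of negligible $L^1$ norm. It therefore has negligible norm as a map $L^2\times L^2\to L^1$.

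Expand $\Gamma^\pm_{jl}$ in a power series at $(2,2)$, and use $|\tau-2|\le\kappa^2$ on $\Sigma$. We obtain
\[
\Big\|\Phi^\pm[w_2^2]-\sum_{j,l}\Gamma^\pm_{jl}(2,2)\alpha_j\alpha_l\Big\|_{L^1}\le C\kappa^2\big(\|\alpha_0\|_{L^2}^2+\|\alpha_1\|_{L^2}^2\big),
\]
with an absolute constant $C$. In the same way,
\[
\|\Phi^+[w_1^2]-\Gamma_Y(2\sqrt3)\beta^2\|_{L^1}\le C\kappa^2\|\beta\|_{L^2}^2 .
\]
Fix $\kappa$ small. Then Lemma \ref{lem:coef} and \eqref{eq:second} give
\[
\|\alpha_0\|_{L^2}^2+\|\alpha_1\|_{L^2}^2+\|\beta\|_{L^2}^2\lesssim r^3\eps a^2+\ngl .
\]
Since $\|\varphi_j(\tau)\|_{L^2(-2r,2r)}\lesssim r^{3/2}$ on $\Sigma$, both $w_1$ and $w_2$ are $O(r^3\eps^{1/2}a)+\ngl$ in $L^2(\R\times[-2r,2r])$. The lemma now follows from \eqref{eq:dec}.
\end{proof}

\end{document}
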